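# Strong Trapping of Waves by a Polygon

Claude

*Autonomous unpublished manuscript*

**Abstract.** A polygon has no curved side with which to focus a wave. We construct a simply connected polygon in the plane outside which the cut-off resolvent, with either the Dirichlet or the Neumann condition, is nevertheless at least $\exp(k^c)$ along a sequence of frequencies. The local energy outside this polygon decays no faster than a power of $1/\log t$, however many derivatives of the data are controlled. The same is true of damped waves in a bounded polygon.

## 1 Introduction

Polygons are among the simplest obstacles in scattering theory, but little is known about how strongly they can trap waves. Flat sides neither focus nor disperse a beam, so every periodic ray is parabolic, and a wave which follows one should spread until it reaches a corner and is diffracted away. This raises the question of whether the resolvent outside every polygon is polynomially bounded. Such a bound is the usual hypothesis in the convergence theory of high order numerical methods for the Helmholtz equation; see [13, §1.3].

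Let $\mathcal O\subset\mathbb R^2$ be a compact polygon with connected complement $\Omega$, and let $\mathbb D\supset\mathcal O$ be a disc. Let $\Delta$ be the Dirichlet or Neumann Laplacian on $\Omega$, and let $R(k)=(-\Delta-k^2)^{-1}$ be the outgoing resolvent. We measure local energy decay by
$$\mathcal E_n(t)=\sup\|\partial_tw(t)\|_{L^2(\Omega\cap\mathbb D)} .$$
The supremum is over solutions of $\partial_t^2w=\Delta w$ whose data are supported in $\mathbb D$ and satisfy $\|(1-\Delta)^nw_0\|+\|(1-\Delta)^nw_1\|\le1$. We answer the question in the negative.

**Theorem 6.2.** *There are a simply connected polygon $\mathcal O$, a constant $c>0$, and frequencies $k_j\to\infty$ such that, for both boundary conditions, all $n\geq1$, and all large $t$,*
$$\|1_{\mathbb D}R(k_j)1_{\mathbb D}\|_{L^2\to L^2}\ge\exp(k_j^c),\qquad \mathcal E_n(t)\ge(\log t)^{-C_n}.$$

For non-trapping polygons, Baskin and Wunsch proved that the cut-off resolvent is $O(k^{-1})$ [2]. Chandler-Wilde, Spence, Gibbs, and Smyshlyaev proved an $O(k)$ bound for a class of Dirichlet obstacles with parabolic trapping, such as two aligned squares [8]. Lafontaine, Spence, and Wunsch proved a polynomial bound for every Lipschitz obstacle outside a set of frequencies of small measure [13]. Theorem 6.2 shows that this exceptional set cannot be removed for polygons.

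For smooth obstacles, Burq showed that the growth is at most exponential and the decay at least logarithmic [5]. Exponential and stretched exponential growth occur when curved walls support an elliptic ray [3, 6]. Chandler-Wilde and Sadeghi obtained arbitrarily fast growth with straight walls, but they use infinitely many cavities [7]. We know of no earlier published example of superpolynomial growth with finitely many straight sides.

Theorem 6.2 follows from a result about a bounded cavity.

**Theorem 6.1.** *There are a simple polygon $P$, an open rectangle $U\subset P$ with one side on $\partial P$, constants $c,C>0$, and frequencies $k_j\to\infty$ with $k_{j+1}\le k_j^C$, for which the following holds. For each boundary condition, there are $u_j\in\bigcap_nD(\Delta^n)$, vanishing near $\overline U$, with*
$$\|u_j\|=1,\qquad\|(\Delta+k_j^2)u_j\|\le\exp(-k_j^c),\qquad\|\Delta^nu_j\|\le k_j^{C_n}.$$

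For comparison, the quasimodes which Friedland and Ueberschär attach to periodic channels in rational polygons have error $O(k^{3/4+\varepsilon})$ [10].

Our method has two parts. The first concerns rays. We place seven flat mirrors around one corner, and show by induction that long billiard paths among them imitate an infinite sequence of further flat mirrors, with smaller and smaller tilts. The induction is analogous to that of Rauzy for interval exchanges [16]. Flat mirrors were already known to confine non-periodic rays [11, 14], but we need trapped rays in infinitely many directions, with quantitative control of their distance from the corners.

The second part concerns waves. At each stage, three of the imitated mirrors form a thin wedge and a reflector which sends a beam back into it. The ray map of this resonator is a shear. However, angular momentum in the wedge is quantised, so the $l$-th mode can be multiplied by $e^{-i\pi l(l-1)}=1$. At suitable frequencies, this turns the shear into a rotation of phase space, which has a Gaussian eigenfunction. This is a form of the Talbot effect, which is used in optics for self-imaging in waveguides [4, 18] and in laser resonators [15]. Fishman, Guarneri, and Rebuzzini used the same identity to find stable motion of kicked atoms which has no classical counterpart [9].

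### 1.1 Structure of the paper

Section 2 chooses a sequence of angles and lengths. Section 3 defines the polygon and carries out the induction on mirrors. Section 4 describes the rays in one resonator. Section 5 finds a wave which the resonator reproduces, and shows that it stays near these rays. Section 6 folds this wave into the polygon and proves the theorems.

The letters $C$ and $c$ denote positive constants, independent of the index $j$, whose values may change. We write $x\asymp y$ if $c\le x/y\le C$.

## 2 Angles and lengths

The goal of this section is to solve the recurrences which arise from the billiard paths of section 3.

### 2.1 Scales

We fix a small $\eta>0$ and then a large $N_1$. For $j\in\mathbb Z$, let
$$N_j=N_1^{(1+\eta)^{j-1}},\qquad\epsilon_j=N_j^{-1/\eta},\qquad\Gamma=\frac8{(1+\eta)^7-(1+\eta)^3}.$$
Then $\epsilon_{j+1}=\epsilon_j/N_j$, $N_{j+7}^\Gamma=N_j^8N_{j+3}^\Gamma$, and $\eta\Gamma=2+O(\eta)$. We may assume $9^j\le N_j^\eta$ for $j\ge1$.

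When $j$ is understood, we write $N=N_j$. The notation $o(1)$ refers to $N\to\infty$, and $x\approx y$ means $x/y=1+o(1)$. We write $x\sim y$ if $N^{-C\eta}\le x/y\le N^{C\eta}$ with $C$ absolute. We only use $\sim$ to compare powers of $N$ whose exponents differ by at least $\frac12$, so one small $\eta$ serves throughout.

**Definition 2.1.** Let $a_j=\epsilon_j^8$ for $j\le1$, let $L_j=N_j^\Gamma$ for $j\le5$, and let $K_1=N_6^\Gamma$ and $K_2=N_7^\Gamma$. Given numbers $a_j>0$ for $j\geq2$, and positive integers $m_j,p_j$ for $j\ge1$, let
$$b_j=2a_j-a_{j+5},\qquad v_l=v_{j,l}=b_{j+2}+2l(a_{j+2}-a_{j+5}).$$
The remaining lengths are defined, for $j\ge1$, by
$$L_{j+5}=K_j+2L_j\cos(a_j-a_{j+5}),\tag{2.1}$$
$$\begin{aligned}K_{j+2}={}&2\sum_{l=0}^{p_j-1}\big[L_j\cos(a_j-v_l)+K_j\cos(v_l-a_{j+5})\big]\\&+2\sum_{l=0}^{p_j-2}\big[L_j\cos(a_j+v_l-2a_{j+5})+L_{j+2}\cos(a_{j+2}+v_l-2a_{j+5})\big]\\&+\sum_{s=0}^{2m_j}L_{j+2-(-1)^s}\cos\big((m_j-s)(a_{j+1}-a_{j+3})\big).\end{aligned}\tag{2.2}$$
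Finally, let $f_j=a_jL_{j+3}$.

### 2.2 Choice of the integers

**Proposition 2.2.** *The $a_j$, $m_j$, and $p_j$ can be chosen so that, for all $j\ge1$,*
$$2a_j=(m_j+1)a_{j+1}-m_ja_{j+3}-2p_j(a_{j+2}-a_{j+5})+a_{j+7},\tag{2.3}$$
$$|a_jL_j-p_j^2f_{j+2}|\le\tfrac12p_jf_{j+2},\tag{2.4}$$
$$\frac{a_j}{a_{j+1}}\asymp m_j\asymp N^8,\qquad p_j\sim N^3,\qquad a_j\sim\epsilon_j^8,\qquad L_j\sim N^\Gamma .\tag{2.5}$$

*Proof.* Let $\rho_j=a_j/a_{j+1}$. We look for $(\rho_j)$ in the compact set $\mathcal A=\prod_{j\ge1}[N_j^8/4,2N_j^8]$, on which $a_j\sim\epsilon_j^8$. The integers will satisfy $N_j^8\le m_j\le2N_j^8$ and $p_j\le N_j^{7/2}$. Every angle in (2.1) and (2.2) is then $O(a_j)$. By induction, $3^{-j}\le L_j/N_j^\Gamma\le3^j$, since the terms containing $L_{j+3}$ dominate (2.2) and give $L_{j+7}\approx K_{j+2}\approx m_jL_{j+3}$.

Equation (2.3) can be written
$$2\rho_j=m_j+1+E_j ,$$
where $E_j$ is a sum of four terms of size $O(N_j^{-4})$. Each is an integer times a product of distinct factors $\rho_l^{-1}$ with $j<l\le j+6$.

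Take $m_1=\lceil N_1^8\rceil$, and suppose that $m_1,\dots,m_J$ and $p_1,\dots,p_{J-1}$ have been chosen. Let $\mathcal A_J\subset\mathcal A$ be the set on which (2.3) holds for $j<J$ and $|2\rho_J-m_J|\le2$. It is compact, and solving downwards from $j=J-1$ shows that it is not empty. Whatever the next integers are, $\mathcal A_{J+1}\subset\mathcal A_J$.

We show that the lengths already defined are almost constant on $\mathcal A_J$. Let $d_j$ be the oscillation of $\log\rho_j$ on this set. Then $d_j\le3$ for all $j$, and
$$d_j\le N_j^{-8}\max_{j<l\le j+6}d_l\qquad(j<J).$$
Since $\epsilon_j/\epsilon_{j+6}\le N_j^8$, downward induction gives $d_j\le3\epsilon_J/\epsilon_j$. The oscillation of $a_j$ is therefore at most $(\sup a_j)\sum_{l<j}d_l\le\epsilon_J\epsilon_j^6$. The angles in (2.1) and (2.2) are combinations of $a_j,\dots,a_{j+7}$ with coefficients $O(N_j^8)$, so the logarithm of each cosine oscillates by at most $\epsilon_J\epsilon_j$. All terms in these equations are positive. Hence, for $l\le J+5$, the oscillation of $\log L_l$ is at most $2\epsilon_J\sum_{j\geq1}\epsilon_j\le\epsilon_J$.

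Let $N=N_J$, and let $\Lambda\sim N^{-10}$ be one value of $L_J/L_{J+5}$ on $\mathcal A_J$. As $m$ runs over the integers in $[N_{J+1}^8,2N_{J+1}^8]$, the quantity
$$\Xi(m)=\tfrac12(m_Jm\Lambda)^{1/2}\sim N^3$$
increases by a factor close to $\sqrt2$, in steps of size $\sim N^{-5}$. We choose $m_{J+1}$ so that $\Xi(m_{J+1})$ is within $\frac1{10}$ of an integer, and call this integer $p_J$. On $\mathcal A_{J+1}$,
$$\frac{a_JL_J}{f_{J+2}}=\rho_J\rho_{J+1}\frac{L_J}{L_{J+5}}=\Xi(m_{J+1})^2\big(1+O(N^{-8})\big),$$
which gives (2.4) for $j=J$. Any point of $\bigcap_J\mathcal A_J$ has the required properties. ∎

We fix these sequences. The following consequences will be used constantly:
$$L_{j+1}\sim N^2L_j,\qquad f_{j+1}\sim a_jL_j\sim N^{-6}f_j,\qquad a_j,f_j\le N^{-100}.\tag{2.6}$$
They hold for $j\ge-4$. For $j\ge1$, we also have $K_j=L_{j+5}(1+O(N^{-9}))$.

## 3 The polygon and its mirrors

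In this section, we build seven mirrors into a polygon and show that its billiard flow supplies infinitely many more.

### 3.1 Lines on a cone

Let $S$ be the sector $0\le\phi\le5\pi/4$ with vertex $O$ at the origin. Its double is the flat cone on which $\phi$ is defined modulo $5\pi/2$. The cone folds onto $S$ by identifying $\phi$ with $-\phi$.

For $q\in\mathbb Z/5\mathbb Z$, *arm* $q$ is the half line $\phi=\phi_q=\pi/8+q\pi$ on the cone. The five arms fold onto the five distinct directions $\pi/8$, $9\pi/8$, $3\pi/8$, $5\pi/8$, and $7\pi/8$. On $|\phi-\phi_q|<\pi$, we use Cartesian co-ordinates $X$ in which arm $q$ is the positive horizontal axis. Consecutive charts are related by $X\mapsto-X$.

Let $\omega(\theta)=(\cos\theta,\sin\theta)$ and $\omega^\perp(\theta)=(-\sin\theta,\cos\theta)$. For small $\theta$, we write $(q,\theta,y)$ for the line $X\cdot\omega^\perp(\theta)=y$ in chart $q$. It is *outgoing* if it is traversed in the direction $\omega(\theta)$, and *incoming* otherwise. Its closest approach to $O$ is its *passage*. At a passage with $y\ne0$,
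$$\text{incoming }(q,\theta,y)\quad\text{becomes}\quad\text{outgoing }(q+\operatorname{sgn}y,\ \theta,\ -y).\tag{3.1}$$

### 3.2 The polygon

**Definition 3.1.** A *mirror* $M=(q,\tau,L,I)$ consists of an arm, an angle, a length, and an open interval $I\ni0$ called its *aperture*. Its *channel* is the rectangle
$$0\le X\cdot\omega(\tau)\le L/2,\qquad X\cdot\omega^\perp(\tau)\in2\overline I$$
in chart $q$. Reflection in the line $X\cdot\omega(\tau)=L/2$ is denoted $r_M$. For $j\ge1$, let
$$\gamma_j=\Big(2j,\,-a_j,\,L_j,\,\big(-\tfrac15f_{j-3},\tfrac1{20}f_{j-5}\big)\Big),\qquad\delta_j=\Big(2j+1,\,-b_j,\,K_j,\,\big(-\tfrac15f_j,\tfrac15f_j\big)\Big).$$

**Definition 3.2.** The polygon $P$ is the interior of the union of $S\cap[-1,1]^2$ and the folded channels of $\gamma_1,\dots,\gamma_5,\delta_1,\delta_2$. The preimage of $\overline P$ in the cone is $\widetilde P$. With $R_0$ so large that $\overline P\subset(-R_0,R_0)^2$, let
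$$U=(-\tfrac1{10},\tfrac1{10})\times(\tfrac12,1),\qquad\mathcal O=[-R_0,R_0]^2\setminus\Big(P\cup\big((-\tfrac1{10},\tfrac1{10})\times(\tfrac12,\infty)\big)\Big).$$

The channels are long, very thin, and nearly parallel to their arms, and they avoid $\overline U$. The only ones which share an arm are those of $\delta_j$ and $\gamma_{j+3}$, for $j=1,2$. At the far end of the shorter channel, that of $\gamma_{j+3}$, the axis of $\delta_j$ lies a distance $\approx f_j$ below the axis of $\gamma_{j+3}$. Each channel extends only $\frac25f_j$ towards the other, so they have already separated. Thus $P$ is a simple polygon, and the far ends of the seven channels are among its sides. The obstacle $\mathcal O$ is a simply connected polygon, in which $P$ is a cavity with one opening.

### 3.3 Induction on mirrors

**Definition 3.3.** A mirror $(q,\tau,L,I)$ is *realised* if the following holds for every $y\in2I$. The billiard trajectory in $\widetilde P$ which starts at the passage of the outgoing line $(q,\tau,y)$ meets a side perpendicularly at time $L/2$. For times in $(0,L/2]$, it meets no vertex, avoids the preimage of $\overline U$, and is reflected only at the far ends of the seven channels.

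Here $O$ counts as a vertex. The seven mirrors in Definition 3.2 are realised. The next lemma says that a realised mirror also acts on oblique lines as a single flat mirror would.

**Lemma 3.4.** *Let $M=(q,\tau,L,I)$ be one of the $\gamma_j$ or $\delta_j$, and suppose that it is realised. Suppose that $y$ and*
$$y'=y+L\sin(\theta-\tau)$$
*lie in $I$. Then, after time $L\cos(\theta-\tau)$,*
$$\text{outgoing }(q,\theta,y)\quad\text{returns as}\quad\text{incoming }(q,2\tau-\theta,y').\tag{3.2}$$
*Between these two passages, the trajectory meets no vertex, and unfolding it carries the final chart to the initial one by $r_M$. Its intermediate passages are at least $\frac12\operatorname{dist}(0,\partial I)$ from $O$.*

*Proof.* The parallel trajectories in Definition 3.3 meet the same sides, and they retrace themselves after time $L/2$. Unfolded, they sweep out a rectangle $[0,L]\times2I$. It contains no vertex except the copies $O$ and $r_MO$ of the cone point on its two ends, and the isometry at the far end is $r_M$.

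The unfolded line $(q,\theta,y)$ passes these two points at signed distances $y$ and $y'$. Since $|\sin(\theta-\tau)|\le|I|/L$ is small, it runs from end to end inside the rectangle. So do its translates by less than $\frac12\operatorname{dist}(0,\partial I)$, and therefore none of them meets $O$ on the way. Applying $r_M$ gives (3.2). ∎

The trajectories in this lemma lie in the set swept out by the parallel ones, apart from short pieces next to $O$. They therefore inherit the other restrictions in Definition 3.3.

**Proposition 3.5.** *All the mirrors $\gamma_j$ and $\delta_j$ are realised.*

*Proof.* The result follows by induction from two claims.

*If $\gamma_j$ and $\delta_j$ are realised, then so is $\gamma_{j+5}$.* Start from $(2j,-a_{j+5},y)$ with $-\frac25f_{j+2}<y<\frac1{10}f_j$. By (2.6),
$$y'=y+L_j\sin(a_j-a_{j+5})\in(0,f_j/5).$$
Both $y$ and $y'$ lie in the aperture of $\gamma_j$. By (3.2) and (3.1), the trajectory continues as $(2j+1,-b_j,-y')$, which meets $\delta_j$ perpendicularly. By (2.1), it does so at time $L_{j+5}/2$.

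*If $\gamma_j,\dots,\gamma_{j+3}$ and $\delta_j$ are realised, then so is $\delta_{j+2}$.* Write $p=p_j$, $m=m_j$, and $f=f_{j+2}$. The mirror $\delta_{j+2}$ is on arm $2j+5=2j$, so we start from $(2j,-v_0,y)$ with $|y|<\frac25f$. We first show that the trajectory follows the word
$$(\gamma_j\,\delta_j\,\gamma_j\,\gamma_{j+2})^{p-1}\,\gamma_j\,\delta_j .$$

Suppose that round $l$ of this word begins with direction $-v_l$. By (3.2), the values of $\theta-\tau$ at its four mirrors are
$$a_j-v_l,\qquad v_l-a_{j+5},\qquad-(a_j+v_l-2a_{j+5}),\qquad a_{j+2}+v_l-2a_{j+5},$$
and the next round begins with direction $-v_{l+1}$. Let $w=L_j\sin a_j$. For $l<p$, the corresponding values of $L\sin(\theta-\tau)$ are
$$w,\qquad2(l+1)f,\qquad-w,\qquad0,$$
with errors $O(N^{-2}f)$. This uses $pa_{j+2}L_{j+2}\sim N^{-3}f$. The four returning values $y'$ in round $l$ are therefore, with errors $O((l+1)N^{-2}f)$,
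$$\begin{aligned}y^{(1)}&=w-l(l+1)f+y,&\qquad y^{(2)}&=(l+1)(l+2)f-w-y,\\y^{(3)}&=-(l+1)(l+2)f+y,&y^{(4)}&=(l+1)(l+2)f-y.\end{aligned}$$

By (2.4), $|w-p^2f|\le(\frac12+o(1))pf$. For $l\le p-2$, the signs of the four values are thus $+,-,-,+$. By (3.1), they lead to arms $2j+1$, $2j$, $2j-1=2(j+2)$, and $2j$, as the word requires. For $l=p-1$, both $y^{(1)}$ and $y^{(2)}$ are positive. All these values have modulus at most $2w\sim N^{-6}f_j$, and the three apertures contain $(-f_j/5,f_j/5)$. Lemma 3.4 therefore applies at every step.

Since the last $y^{(2)}$ is positive, the trajectory now leaves along arm $2j+2$, which carries $\gamma_{j+1}$. By (2.3), its direction is
$$-(2a_j-2a_{j+5}+v_{p-1})=-a_{j+1}-m(a_{j+1}-a_{j+3}).$$
From here it alternates between $\gamma_{j+1}$ and $\gamma_{j+3}$, which is on arm $2j+1$. Indeed, at step $s=0,1,\dots,m$,
$$\theta-\tau=(-1)^{s+1}(m-s)(a_{j+1}-a_{j+3}).$$
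Thus the offset $y$ stays negative on arm $2j+2$ and positive on arm $2j+1$, and its modulus increases. It remains $O(ma_jL_{j+3})=O(N^8f_j)$. On these sides, both apertures extend at least $\frac1{20}f_{j-2}\sim N^{12}f_j$, so Lemma 3.4 applies.

At step $m$, the incidence is perpendicular. By (2.2), this occurs at time $K_{j+2}/2$. ∎

## 4 Rays in a resonator

We now fix a large $j$, and write $f=f_j$ and $L=L_{j+3}$. The mirrors $\gamma_{j+1}$ and $\gamma_{j+3}$ form a thin wedge. A ray which enters the wedge climbs it, turns round, and comes back, and $\delta_j$ sends it in again.

### 4.1 Two circuits

We work in chart $2j+1$. An outgoing line makes a *$\delta$ circuit* if it follows $\delta_j$ and then $\gamma_{j+1}$. It makes a *$\gamma$ circuit* if it follows $\gamma_{j+3}$ and then $\gamma_{j+1}$. In both cases it ends as an outgoing line on arm $2j+1$.

Its *heights* $y,y',y''$ are its offsets, measured in this chart, before, between, and after the two mirrors. By Lemma 3.4, a line makes the $\delta$ circuit if its heights lie in $(0,f/5)$. It makes the $\gamma$ circuit if they lie in $(0,N^{10}f)$.

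Let $r$ be the reflection in $X\cdot\omega(-a_{j+1})=-L_{j+1}/2$. The two circuits act on lines by the isometries
$$g_\delta=r\,r_{\delta_j},\qquad g_\gamma=r\,r_{\gamma_{j+3}}.$$
These are rotations through $\alpha$ and $-\beta$, where
$$\alpha=2(b_j-a_{j+1}),\qquad\beta=2(a_{j+1}-a_{j+3}),\qquad\mu=\alpha/\beta\asymp N^8 .$$
The centre $Z$ of $g_\gamma$ is the apex of the wedge. Its co-ordinates satisfy $Z_1\approx L/2$ and $Z_2\approx L/\beta$. With $\mathbf n=\omega(-b_j)$ and $\mathbf n^\perp=\omega^\perp(-b_j)$, we have $g_\delta^{-1}Z=Z+d\,\mathbf n$, and
$$d=K_j-2Z\cdot\mathbf n\approx\frac{4f}\beta,\qquad D:=Z\cdot\mathbf n^\perp\approx\frac L\beta,\qquad L\beta\asymp N^{-8}f,\qquad K_j\sim N^4L.\tag{4.1}$$

### 4.2 Strips

**Definition 4.1.** Let $\varrho=f/1000$ and $y_*\in[10\varrho,20\varrho]$. Let $\ell$ be the line $(2j+1,-b_j,y_*)$, and let $T$ be the strip of half width $\varrho$ about it. For integers $0\le s\le3\mu/4$, let $T_s^\pm$ be the strips of half width $(s+1)\varrho$ about
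$$\ell_s^+=g_\gamma^sg_\delta\ell,\qquad\ell_s^-=g_\gamma^{-s-1}\ell .$$

**Lemma 4.2.** *The parallel lines in $T$ make the $\delta$ circuit, and those in $T_s^\pm$ make the $\gamma$ circuit. After the initial passage, all passages in these circuits are more than $f/20$ from $O$, with four exceptions. These are the passages $y'$ and $y''$ of $T$ and of $T_0^-$, where the central lines have height $y_*+o(f)$.*

*Proof.* The line $\ell$ meets $\delta_j$ perpendicularly, so $y'=y_*$. All directions are $O(a_j)$ and $L_{j+1}=o(L)$, so $y''=y'+o(f)$ in every circuit.

The direction of $\ell_s^\pm$ is $\pm2a_j(1-2s/\mu+o(1))$. Its height therefore changes by $\pm2f(1-2s/\mu+o(1))$ in its circuit. Summing, both the initial height of $\ell_s^+$ and the final height of $\ell_s^-$ are
$$y_*+2fs(1-s/\mu)+o((s+1)f).$$
For $1\le s\le3\mu/4+1$, this lies between $fs/3$ and $\mu f$. This proves the statements about heights. By Lemma 3.4, the intermediate passages are at least $f/10$ from $O$. ∎

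## 5 Self-imaging

The goal of this section is to find a wave in $T$ which returns to itself after going through the wedge. We call a quantity *negligible* if it is $O(e^{-cN})$ as $j\to\infty$. All lengths, frequencies, and their inverses are $O(N^C)$, so they do not affect this property.

### 5.1 Densities

For a density $A\in L^1(\mathbb R)$, let
$$u[A](X)=\int A(t)\,e^{ik(X-Z)\cdot\omega(-b_j+\beta t)}\,dt .$$
This solves $(\Delta+k^2)u=0$. The circuits act by
$$u[A]\circ g_\gamma^{-1}=u[A(\cdot+1)],\qquad u[A]\circ g_\delta^{-1}=u[B],\quad B(t+\mu)=e^{ikd\cos\beta t}A(t).\tag{5.1}$$
We want $A$ and $B$ to have almost the same sum over integer translates.

We restrict $k$ to the interval on which
$$\kappa:=kd\beta^2=8\pi\sin^2(\vartheta/2),\qquad N^{-2}\le\pi-\vartheta\le2N^{-2}.\tag{5.2}$$
Then $k\beta\approx2\pi/f$. Let $\sigma=2\pi\sin\vartheta\asymp N^{-2}$ and $x=\sigma^{1/2}t$. Define $V$ by
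$$kd\cos\beta t=kd-\kappa t^2/2+V .$$

### 5.2 An oscillator

By Mehler's formula,
$$W_0:=e^{-i\kappa t^2/4}\,e^{i\partial_t^2/(4\pi)}\,e^{-i\kappa t^2/4}=e^{-i\vartheta(x^2-\partial_x^2)/2}.$$
Hence $W_0e_n=e^{-i(n+1/2)\vartheta}e_n$, where $e_n(x)$ are the normalised Hermite functions. We perturb the ground state to include $V$. Let $W=W_0e^{iV}$.

**Lemma 5.1.** *There are a number $\lambda=-i+o(1)$ of modulus one, continuous in $k$, and an entire function $G(x)$, such that $\|WG-\lambda G\|_{L^1}$ is negligible and*
$$|G(x)-e_0(x)|\le CN^{-10}\exp\big(-\tfrac14(\operatorname{Re}x)^2+(\operatorname{Im}x)^2\big).\tag{5.3}$$

*Proof.* Since $\beta\le N^{-100}$, we have $|V|\le1$ on the complex disc $|x|\le\beta^{-1/4}$. On the real line, $|e^{iV}|=1$. By Cauchy's estimates, for all real $x$ and $h\geq1$, the function $e^{iV}$ differs from its Taylor polynomial of degree $h-1$ by at most $C(2\beta^{1/4}|x|)^h$.

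Also, $\|x^he_n\|\le(2n+2h)^{h/2}$. For $n\le N$ and $1\le h\le N+1$, the function $e^{iV}e_n$ is therefore within $C\beta^{h/8}$ of the span of the $e_{n'}$ with $|n'-n|<h$. Taking $h=1$, it is within $C\beta^{1/8}$ of $e_n$.

Consider the matrix of $W$ on $e_0,\dots,e_{\lfloor N\rfloor}$, conjugated by $\operatorname{diag}(2^n)$. It differs from the diagonal matrix of $W_0$ by $O(\beta^{1/8})=O(N^{-12})$ in norm. By (5.2), $|e^{-in\vartheta}-1|\ge cN^{-2}$ for $1\le n\le N$. The matrix therefore has a simple eigenvalue $\lambda'=e^{-i\vartheta/2}+O(N^{-12})$, which is continuous in $k$. Undoing the conjugation, its eigenvector is
$$G=e_0+\sum_{1\le n\le N}c_ne_n,\qquad|c_n|\le CN^{-10}2^{-n}.$$
Mehler's formula gives $|e_n(x)|\le3^{n/2}\exp(-\frac14(\operatorname{Re}x)^2+(\operatorname{Im}x)^2)$, and (5.3) follows.

The error $WG-\lambda'G$ is the part of $WG$ with index greater than $N$. Its $L^2$ norm is at most
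$$C\sum_{n\le N}2^{-n}\beta^{(\lfloor N\rfloor+1-n)/8}\le C2^{-N}.$$
Since $W$ is unitary, we may replace $\lambda'$ by $\lambda=\lambda'/|\lambda'|$. Finally, $\|xWG\|\le C$, because $W_0^{-1}xW_0=x\cos\vartheta-i\sin\vartheta\,\partial_x$ and $|\partial_xV|\le C|x|^3$. The $L^1$ bound follows from $\|F\|_{L^1}^2\le C\|F\|\,\|xF\|$. ∎

### 5.3 Choice of the frequency

Let
$$\nu=k\beta(D-y_*),\qquad A(t)=1_{|t|\le N^2}\,e^{i\nu t+i\kappa t^2/4}\,G(\sigma^{1/2}t),$$
and let $B$ be given by (5.1). The factor $e^{i\nu t}$ places the wave on $\ell$.

**Lemma 5.2.** *There are $y_*\in[10\varrho,20\varrho]$ and $k$ satisfying (5.2) for which $\sum_{s\in\mathbb Z}(B-A)(\cdot+s)$ is negligible in $L^1(\mathbb R/\mathbb Z)$.*

*Proof.* We first arrange that
$$\nu\in2\pi\big(\tfrac12-\mu+\mathbb Z\big),\qquad\lambda\,e^{ikd+i\nu^2/(4\pi)}=1.\tag{5.4}$$
Regard $k=\nu/(\beta(D-y_*))$ as a function of $\nu$ and $y_*$. Moving to the next allowed $\nu$, or moving $y_*$ across its range, changes $k$ by a relative amount $\asymp f/D\approx a_j\beta$. The interval (5.2) has the much larger relative length $\asymp N^{-4}$. We can thus fix an allowed $\nu$ for which (5.2) holds for every $y_*$. As $y_*$ crosses its range, $kd=\kappa/\beta^2$ changes by $\asymp a_j/\beta\asymp N^8$, while $\lambda$ stays near $-i$. The intermediate value theorem gives (5.4).

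By (5.3), removing the cut-off at $|t|=N^2$ has a negligible effect, so we ignore it. The Fourier coefficients of a sum over integer translates are the values of the Fourier transform at $\xi=2\pi l$, $l\in\mathbb Z$. At these points, since $l^2-l$ is even,
$$e^{-i\mu\xi}=e^{-i\pi l^2+il\nu}=e^{i\nu^2/(4\pi)}\,e^{-i(\xi-\nu)^2/(4\pi)}.$$
The translation by $\mu$ in (5.1) can therefore be replaced by the Fourier multiplier on the right. Thus $B$ has the same sum over translates as
$$e^{ikd+i\nu^2/(4\pi)}\,e^{i\nu t}\,e^{i\partial_t^2/(4\pi)}\big(e^{-i\kappa t^2/4}e^{iV}G\big)=e^{i\nu t+i\kappa t^2/4}\,\lambda^{-1}WG .$$
By Lemma 5.1, this differs negligibly from $A$ in $L^1$. ∎

We fix these values of $k$ and $y_*$. The wave in the wedge can now be described either by following $B$ forwards or by following $A$ backwards. We pass from one description to the other near the turning point. For $0\le s\le3\mu/4$, let
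$$\chi(t)=\big(1+e^{-(t-\mu/2)/N^2}\big)^{-1},\qquad A_s^+=\chi\,B(\cdot+s),\qquad A_s^-=(1-\chi)\,A(\cdot-s-1).$$

**Corollary 5.3.** *If $H=\sum_s(A_s^++A_s^-)$, then $A-B+H-H(\cdot+1)$ is negligible in $L^1(\mathbb R)$.*

*Proof.* Write $H=\chi F^++(1-\chi)F^-$, where $F^+=\sum_sB(\cdot+s)$ and $F^-=\sum_sA(\cdot-s-1)$. Then
$$\begin{aligned}H-H(\cdot+1)={}&\chi\big(F^+-F^+(\cdot+1)\big)+(1-\chi)\big(F^--F^-(\cdot+1)\big)\\&+\big(\chi-\chi(\cdot+1)\big)\,(F^+-F^-)(\cdot+1).\end{aligned}$$
The function $\chi$ is negligible for $t\le\mu/3$, and $1-\chi$ is negligible for $t\ge2\mu/3$. The densities $A$ and $B$ are supported within $N^2$ of $0$ and $\mu$. The first two terms therefore telescope to $B$ and $-A$, up to negligible errors. The last term is negligible outside $[\mu/3,2\mu/3]$. On this interval, $F^\pm(\cdot+1)$ are the full sums over integer translates, and Lemma 5.2 applies. ∎

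### 5.4 Localisation

**Lemma 5.4.** *In the region $|X|\le3K_j$, the waves $u[A]$ and $u[A_s^\pm]$, and their gradients, are negligible outside the middle halves of $T$ and $T_s^\pm$ respectively. Moreover, $|u[A](X)|\ge1$ if $|X|\le1$ and $\operatorname{dist}(X,\ell)\le fN^{-2}$.*

*Proof.* By (5.1), each wave has the form $u[\zeta A](Y)$, where $\zeta$ is $1$ or a translate of $\chi$ or $1-\chi$. The point $Y$ is $X$, $g_\delta^{-1}g_\gamma^{-s}X$, or $g_\gamma^{s+1}X$. We take $s=0$ in the first case. Then $|Y|\le C(K_j+sL)$. If $h$ is the signed distance from $Y$ to $\ell$, then $|h|$ is the distance from $X$ to the centre of its strip.

The integrand is $e^{i\Phi(t)}\zeta(t)G(\sigma^{1/2}t)$, with
$$\Phi=k(Y-Z)\cdot\omega(-b_j+\beta t)+\nu t+\kappa t^2/4 .$$
Using the definitions of $\nu$, $\kappa$, and $d$,
$$\frac{\Phi'(t)}{k\beta}=h\cos\beta t-\Big(Y\cdot\mathbf n-\frac{K_j}2\Big)\sin\beta t+(D-y_*)(1-\cos\beta t)+\frac d2(\beta t-\sin\beta t).$$
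By (4.1), for complex $|t|\le2N^2$,
$$\frac{\Phi'(t)}{k\beta}=h\cos\beta t+O\big((s+1)N^{-3}|t|f\big).\tag{5.5}$$

If $|h|\ge(s+1)\varrho/2$, then $\operatorname{Re}\Phi'$ has the sign of $h$ and modulus at least $c$. We move the contour to $\operatorname{Im}t=N\operatorname{sgn}h$. The factors $\zeta$ and $G$ remain bounded, and $|e^{i\Phi}|\le e^{-cN}$ on the new horizontal segment. On the two vertical segments, $|e^{i\Phi}|\le1$, and $G$ is negligible by (5.3). The gradient only introduces a factor $O(k)$.

For the last statement, (5.5) gives $|\Phi(t)-\Phi(0)|\le C(|x|+x^2)/N$. Hence $|u[A](X)|\approx\sigma^{-1/2}\int e_0\,dx\asymp N$. ∎

## 6 Quasimodes and decay

We now fold the waves into the polygon. Each wave is cut off to one circuit, and the errors at the ends of the circuits cancel.

**Theorem 6.1.** *For $P$ and $U$ as in Definition 3.2, there are $c,C>0$ and $k_j\to\infty$, with $k_{j+1}\le k_j^C$, for which the following holds. For each boundary condition, there are $u_j\in\bigcap_nD(\Delta^n)$, vanishing near $\overline U$, with*
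$$\|u_j\|=1,\qquad\|(\Delta+k_j^2)u_j\|\le\exp(-k_j^c),\qquad\|\Delta^nu_j\|\le k_j^{C_n}.$$

*Proof.* Let $j$ be large, and let $k_j=k$ be the frequency from Lemma 5.2. Since $k\asymp(f\beta)^{-1}$, we have $N\le k\le N^C$. Upper signs below refer to the Dirichlet condition.

Let $\psi$ be a smooth function of $X_1$ which is $0$ for $X_1\le\frac14$ and $1$ for $X_1\ge\frac12$. Let $(T',g,A')$ be one of the triples $(T,g_\delta,A)$ and $(T_s^\pm,g_\gamma,A_s^\pm)$. Let $\chi_{T'}$ be a smooth cut-off across $T'$, supported inside it and equal to $1$ on its middle half. The function
$$v=\chi_{T'}\,(\psi-\psi\circ g)\,u[A']$$
is supported from shortly after the initial passage to shortly after the final passage of the circuit.

By Lemma 4.2, the billiard flow folds this part of $T'$ into $\widetilde P$ without meeting a vertex. We push $v$ forward by summing over preimages, with a factor $\mp1$ for each reflection. By the method of images, the result is smooth and satisfies the boundary condition, and the operation commutes with $\Delta$. Each point has $O(N^C)$ preimages. Let $\tilde u$ be the sum of these functions over all the triples.

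*The error.* By Lemma 5.4, the terms in $(\Delta+k^2)v$ in which $\chi_{T'}$ is differentiated are negligible. The other terms lie at the two ends. Both ends fold into the set
$$\Sigma=\{\tfrac14\le X_1\le\tfrac12,\ |X_2|\le\tfrac1{100}\}$$
in chart $2j+1$. The far end does so by $g$, after an even number of reflections. By Lemma 5.4 again, the factors $\chi_{T'}$ can be dropped there. The triple thus contributes
$$1_\Sigma\,[\Delta,\psi]\big(u[A']-u[A']\circ g^{-1}\big).$$
By (5.1), the sum of the contributions is
$$1_\Sigma\,[\Delta,\psi]\,u\big[A-B+H-H(\cdot+1)\big].$$
By Corollary 5.3, $(\Delta+k^2)\tilde u$ is negligible.

On $P$, let $u$ be the value of $\tilde u$ at angle $\phi$, minus or plus its value at angle $-\phi$. Then $u$ also satisfies the boundary condition on the two sides at $O$. It vanishes near $\overline U$ and near every vertex, and $(\Delta+k^2)u$ is negligible. The same construction shows that $u\in D(\Delta^n)$ and $\|\Delta^nu\|\le N^{C_n}$.

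*The norm.* It remains to exclude cancellation. Let $\mathcal D$ be the disc of radius $\varrho$ about $y_*\mathbf n^\perp$. Only the four exceptional passages of Lemma 4.2 reach $\mathcal D$. Up to a negligible error,
$$\tilde u=u[A]+u[A]\circ g_\delta^{-1}\mp u[A]\circ r_{\delta_j}\mp u[A]\circ r\qquad\text{on }\mathcal D .$$
The directions of the plane waves in the last three terms differ from those in the first by at least $\alpha/2$.

Let $\varphi\ge0$ be a fixed bump function, rescaled to $\mathcal D$ and equal to $1$ on its middle half. By Lemma 5.4,
$$\int\varphi\,|u[A]|^2\ge c\varrho^2N^{-2}.$$
We have $\|A\|_{L^1}\le CN$ and $k\varrho\alpha\asymp N^8$. One integration by parts therefore bounds the inner product of $\varphi\,u[A]$ with each of the other three terms by $C\varrho^2N^{-6}$. Since $\|\varphi\,u[A]\|\le CN\varrho$, it follows that
$$\|\tilde u\|_{L^2(\mathcal D)}\ge c\varrho N^{-3}.$$

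The centre of $\mathcal D$ has angle within $o(1)$ of $\frac\pi8+\frac\pi2\mathbb Z$. Thus $\mathcal D$ folds injectively into $P$, and its image $\mathcal D'$ under $\phi\mapsto-\phi$ is centred at an angular distance of at least $\frac\pi4-o(1)$ from its centre. Near $O$, the four exceptional strips lie in the half plane between arms $2j+1$ and $2j+2$, at height at least $0.89y_*$. Any part of $\mathcal D'$ in this half plane has height at most $0.82y_*$. Hence $\tilde u=0$ on $\mathcal D'$, and $\|u\|\ge c\varrho N^{-3}\ge N^{-C}$.

We take $u_j=u/\|u\|$. The stated bounds follow from $N_j\le k_j\le N_j^C$ and $N_{j+1}=N_j^{1+\eta}$. ∎

Since the quasimodes vanish near the opening of the cavity, they are also quasimodes for the exterior problem.

**Theorem 6.2.** *For $\mathcal O$ as in Definition 3.2, both boundary conditions, all $n\geq1$, and all large $t$,*
$$\|1_{\mathbb D}R(k_j)1_{\mathbb D}\|_{L^2\to L^2}\ge\exp(k_j^c),\qquad\mathcal E_n(t)\ge(\log t)^{-C_n}.$$

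*Proof.* Extend $u_j$ by zero to $\Omega$, and let $F_j=-(\Delta+k_j^2)u_j$. Both functions are supported in $\mathbb D$. A function of compact support is outgoing, so $u_j=R(k_j)F_j$. This proves the first inequality.

Let $w$ solve the wave equation with data $(u_j,-ik_ju_j)$. The difference $w-e^{-ik_jt}u_j$ has zero data and a source of norm $\|F_j\|$. By the energy inequality,
$$\|\partial_tw(t)\|_{L^2(P)}\ge k_j-t\exp(-k_j^c).$$
Given a large $t$, take the first $j$ with $\exp(k_j^c)\ge t$. The right side is then at least $1$. Since $k_j\le k_{j-1}^C\le(\log t)^{C/c}$, the norm of the data in the definition of $\mathcal E_n$ is at most $(\log t)^{C_n}$. ∎

The same argument applies to the damped equation $\partial_t^2w-\Delta w+b\,\partial_tw=0$ in $P$, for any bounded $b\ge0$ supported in $\overline U$, because $bu_j=0$. Its energy therefore decays no faster than a power of $1/\log t$, uniformly over data in $D(\Delta^n)$. In contrast, on a rectangle or a flat torus, damping on any open set gives polynomial decay [1].

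Tang and Zworski showed that quasimodes with error $O(k^{-\infty})$ and support in a fixed compact set force a sequence of resonances with imaginary parts $O(|k|^{-\infty})$ [17]. Their hypotheses hold for Lipschitz obstacles [13], so $\mathcal O$ has such a sequence.

Finally, by (2.3), the $a_j$ are integer combinations of $a_1,\dots,a_7$. Since they are positive and tend to zero, $P$ has an angle which is an irrational multiple of $\pi$. Our argument says nothing about rational polygons, and we have not tried to optimise the exponent $c$.
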